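\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Om}{\Omega}
\newcommand{\bdy}{\partial}
\newcommand{\setm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\uP}{\overline{P}}
\newcommand{\lP}{\underline{P}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Resolutivity of Borel data for nonlinear local\\ and fractional Dirichlet problems}
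\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small {\bf Abstract}
We study the Perron method for weighted and for fractional equations of
$p$-Laplace type in arbitrary bounded open sets. We show that characteristic
functions of Borel sets are resolutive and that nonlinear harmonic measure is
inner regular on Borel sets. On the other hand, Brelot's resolutivity theorem
fails for every $p\ne2$: there is a nonresolutive Borel function with three
values, already for the $p$-Laplacian in a disc. We also prove that bounded
semicontinuous functions are resolutive, and that sets of zero capacity never
affect Perron solutions with bounded data. Resolutivity of analytic sets turns
out to be equivalent to analytic determinacy.}

\section{Introduction}

Throughout, $1<p<\infty$ and $\Om\subset\R^n$ is a nonempty bounded open set,
whose boundary may be arbitrarily irregular. We write $J(t)=|t|^{p-2}t$ and
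$\Om^c=\R^n\setm\Om$.

We consider the Dirichlet problem in $\Om$ for the \emph{local} equation
\begin{equation}\label{eq-L}
\Div\A(x,\nabla u)=0
\end{equation}
of weighted $p$-Laplace type, and for the \emph{nonlocal} equation
\begin{equation}\label{eq-N}
\mathrm{p.v.}\int_{\R^n}J(u(x)-u(y))\,k(x,y)\,dy=0,
\end{equation}
where $0<s<1$ and $k$ is a symmetric measurable kernel comparable to
$|x-y|^{-n-sp}$. The precise assumptions are in Section~\ref{sect-prelim}.
The data are given on the compact metrizable space
\[
X=\bdy\Om\quad\text{for \eqref{eq-L}},\qquad
X=\Om^c\cup\{\infty\}\quad\text{for \eqref{eq-N}}.
\]
To each bounded $f:X\to\R$, the Perron method assigns two solutions
$\lP f\le\uP f$. If they agree, then $f$ is \emph{resolutive} and we denote
them by $Pf$. The \emph{harmonic measure} of $E\subset X$ is the function
$\omega(E)=\uP\chi_E$.

Continuous data are well understood. They are resolutive, and the boundary
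points at which they are attained are described by a Wiener criterion. For
\eqref{eq-L}, see Heinonen--Kilpel\"ainen--Martio~\cite{HKM}.
J.~Bj\"orn~\cite{JB} obtained the Wiener criterion and the Kellogg property for
$(-\Delta)^s$ by applying this weighted Perron theory to the
Caffarelli--Silvestre extension~\cite{CS}. The general equation~\eqref{eq-N} is
treated in Kim--Lee--Lee~\cite{KLL}, Bj\"orn--Bj\"orn--Kim~\cite{BBK1},
\cite{BBK2} and Kim--Lee--Weidner~\cite{KLW}.

Discontinuous data are needed to define harmonic measure, and they also enter
the proof in~\cite{JB}. For the Laplacian, every bounded Borel function is
resolutive by a theorem of Brelot~\cite{Brelot} from 1939. Its proof depends on
representing solutions as integrals. To our knowledge, it has been an open
question whether the theorem holds for nonlinear equations, even for
characteristic functions and the $p$-Laplacian in a disc. The following two
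theorems, proved in Sections~\ref{sect-Borel} and~\ref{sect-ex}, show that the
answer is yes for functions with two values and no for functions with three.

\begin{thm}\label{thm-Borel}
For both \eqref{eq-L} and \eqref{eq-N}, the characteristic function of every
Borel set $E\subset X$ is resolutive. Moreover,
$\omega(E)+\omega(X\setm E)=1$ and
\[
\omega(E)=\sup_{\text{\rm compact }K\subset E}\omega(K)
=\inf_{\text{\rm open }G\supset E}\omega(G)\quad\text{in }\Om.
\]
More generally, $g_0\chi_{X\setm E}+g_1\chi_E$ is resolutive for all
$g_0,g_1\in C(X)$.
\end{thm}

\begin{thm}\label{thm-counter}
Let $p\ne2$ and consider either
\begin{itemize}
\item[\rm(a)] the equation $\Div(|\nabla u|^{p-2}\nabla u)=0$ in the unit disc
$\Om\subset\R^2$, or
\item[\rm(b)] any equation~\eqref{eq-N} in
$\Om=(-2,2)^n\setm(\Gamma\times[0,1]^{n-1})$, where $\Gamma\subset[0,1]$ is a
suitable Cantor set of zero length, depending on the equation.
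\end{itemize}
Then there are sets $G\subset K\subset\bdy\Om$, with $G$ open in $X$ and $K$
compact, such that $\chi_G+\chi_K$ is not resolutive.
\end{thm}

In particular, a sum of two bounded resolutive functions need not be resolutive.

The nonlinear Perron method goes back to
Granlund--Lindqvist--Martio~\cite{GLM}. For local equations, resolutivity was
known for continuous data (Kilpel\"ainen~\cite{Kilp} and
\cite[Theorem~9.25]{HKM}), for bounded semicontinuous data when $\Om$ is regular
\cite[Chapter~9]{HKM}, for Sobolev data
(Bj\"orn--Bj\"orn--Shanmugalingam~\cite{BBS}) and for certain data with jump
discontinuities (A.~Bj\"orn~\cite{AB}). See also
Bj\"orn--Bj\"orn~\cite[Chapter~10]{BB}. Perron solutions for~\eqref{eq-N} were
studied by Lindgren--Lindqvist~\cite{LL},
Korvenp\"a\"a--Kuusi--Palatucci~\cite{KKP2} and in~\cite{BBK1}, whose definition
we follow.

The first step towards Theorem~\ref{thm-Borel} is to deal with the irregular
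boundary points. This is done in Section~\ref{sect-energy}.

\begin{thm}\label{thm-inv}
The following hold for both \eqref{eq-L} and \eqref{eq-N}.
\begin{itemize}
\item[\rm(a)] If two bounded functions $f_1,f_2:X\to\R$ agree outside a set of
zero capacity, then $\uP f_1=\uP f_2$ and $\lP f_1=\lP f_2$.
\item[\rm(b)] Every bounded semicontinuous $f:X\to\R$ is resolutive. If
$g_j\in C(X)$ converge monotonically to $f$, then $Pg_j\to Pf$ in $\Om$.
\end{itemize}
\end{thm}

No measurability is assumed in~(a). Such invariance was proved for continuous
and Sobolev data in \cite{BBS} and~\cite{BBK1}, and for the harmonic measure of
compact sets, in the local case, by Kurki~\cite{Kurki}.

Inner regularity is usually derived from Choquet's capacitability theorem.
This is not possible here: Llorente--Manfredi--Wu~\cite{LMW} showed that for
$p\ne2$, the $p$-harmonic measure in a half-plane is not a Choquet capacity and
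is not even subadditive on null sets. We use instead Martin's
theorem~\cite{Martin75} that Borel games are determined. Our last result shows
that the connection with games is inherent in the problem.

\begin{thm}\label{thm-analytic}
In each of the situations in Theorem~\ref{thm-counter}, $\chi_E$ is resolutive
for all analytic sets $E\subset X$ if and only if all analytic games are
determined.
\end{thm}

Analytic determinacy follows from the existence of a measurable cardinal
(Martin~\cite{Martin70}), and fails in G\"odel's constructible universe (see
Harrington~\cite{Harr}). Thus, for $p\ne2$, the resolutivity of analytic subsets
of the circle cannot be proved in ZFC, if ZFC is consistent. For $p=2$ it is
classical.

The analytic tool in all the proofs is Lemma~\ref{lem-key}. It measures the
effect of perturbing bounded data by a Sobolev function, with a constant that
does not depend on the energy of the data. Its proof uses a change of the
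dependent variable in the spirit of Kazdan--Kramer~\cite{KK}. The use of
determinacy was suggested by the tug-of-war games of Peres--Sheffield~\cite{PS}
and by Martin's work~\cite{Martin98} on Blackwell games. Our game involves no
randomness, however, and is closer to that of Karchmer--Wigderson~\cite{KW}.
The counterexamples use lacunary sums as in Wolff~\cite{Wolff} and~\cite{LMW}.
In the disc, they rely on the periodic $p$-harmonic functions of
Wolff~\cite{Wolff} and Lewis~\cite{Lewis}.

\section{Weights, kernels and Perron solutions}
\label{sect-prelim}

This section sets up a common notation for the two equations and collects the
known results that we need. Fix $\Lambda\ge1$ and let $D\subset\R^n$ be open.

In the local case, $n\ge2$ and $d\mu=w\,dx$, where $w$ is a $p$-admissible
weight in the sense of~\cite{HKM}. Examples are $w=1$ and the weights
$|x_n|^a$, $-1<a<p-1$, considered in~\cite{JB}. The Carath\'eodory function $\A$
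satisfies
\begin{gather*}
\A(x,\xi)\cdot\xi\ge\Lambda^{-1}w(x)|\xi|^p,\qquad
|\A(x,\xi)|\le\Lambda w(x)|\xi|^{p-1},\\
(\A(x,\xi)-\A(x,\xi'))\cdot(\xi-\xi')>0,\qquad
\A(x,\lambda\xi)=J(\lambda)\A(x,\xi)
\end{gather*}
for a.e.\ $x$ and all $\xi\ne\xi'$ and $\lambda\in\R$. We let $W(D)$ be the
weighted Sobolev space $H^{1,p}(D;\mu)$ and put
\[
[u]_D^p=\int_D|\nabla u|^p\,d\mu,\qquad
\E(u,\zeta)=\int\A(x,\nabla u)\cdot\nabla\zeta\,dx.
\]

In the nonlocal case, $n\ge1$, $\mu$ is Lebesgue measure, $k(x,y)=k(y,x)$ and
$\Lambda^{-1}\le k(x,y)|x-y|^{n+sp}\le\Lambda$. With $\delta u=u(x)-u(y)$, put
\[
[u]_D^p=\int_D\int_{\R^n}\frac{|\delta u|^p}{|x-y|^{n+sp}}\,dy\,dx,\qquad
\E(u,\zeta)=\int_{\R^n}\int_{\R^n}J(\delta u)\,\delta\zeta\,k\,dy\,dx.
\]
Here $W(D)$ consists of the measurable $u:\R^n\to\R$ with $u\in L^p(D)$ and
$[u]_D<\infty$. In this case, bounds and inequalities for functions in $W(D)$
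refer to all of $\R^n$, unless a set is specified.

In both cases, $W(D)$ has the norm $\|u\|_{L^p(D,\mu)}+[u]_D$, and $W_0(D)$ is
the closure of $C_0^\infty(D)$. The bounded functions in $W(D)$ form an algebra.
For $D\subset\Om$, the space $W(D)$ is stable under composition with Lipschitz
functions, and $W_0(D)$ is a reflexive lattice containing all Lipschitz
functions that vanish outside $D$. A function $\zeta\in W(D)$ belongs to
$W_0(D)$ if it has compact support in $D$, or if $0\le\zeta\le h$ for some
$h\in W_0(D)$. We also have the Poincar\'e inequality
\begin{equation}\label{eq-PI}
\|\zeta\|_{L^p(D,\mu)}\le C[\zeta]_D,\qquad\zeta\in W_0(D),\ D\subset\Om,
\end{equation}
with $C$ independent of $D$. See \cite[Chapter~1]{HKM} and
\cite[Section~2]{BBK2}.

A set $E\subset\R^n$ has \emph{zero capacity} if there are $\psi\in W(\R^n)$ of
arbitrarily small norm, with $0\le\psi\le1$ and $\psi=1$ in a neighbourhood of
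$E$. A property holds \emph{q.e.}\ if it holds outside such a set.

All our solutions and supersolutions are bounded. Thus, a
\emph{supersolution} in $\Om$ is a bounded function $v$ which belongs to $W(D)$
for all open $D\Subset\Om$ and satisfies $\E(v,\zeta)\ge0$ for
$0\le\zeta\in C_0^\infty(\Om)$. The inequality extends to $0\le\zeta\in W_0(D)$
whenever $D\subset\Om$ and $v\in W(D)$. The function $-v$ is then a
\emph{subsolution}, and a \emph{solution} is both a sub- and a supersolution.
A supersolution is \emph{regularized} if
$v(x)=\operatorname{ess\,lim\,inf}_{y\to x}v(y)$ for all $x\in\Om$.

\begin{deff}\label{def-Perron}
For bounded $f:X\to\R$, let $\cU_f$ be the class of regularized supersolutions
$v$ in $\Om$ such that
\[
\liminf_{\Om\ni y\to z}v(y)\ge f(z)\quad\text{for all }z\in\bdy\Om
\]
and, in the nonlocal case, $v\ge f$ a.e.\ in $\Om^c$. In $\Om$, we define
$\uP f=\inf_{v\in\cU_f}v$ and $\lP f=-\uP(-f)$.
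\end{deff}

Bounded superharmonic functions are the same as regularized supersolutions, by
\cite[Theorem~7.25]{HKM} and~\cite{KKP2}. Truncation therefore shows that these
are the usual Perron solutions.

The facts (P1)--(P4) below can be found in \cite[Chapters~3, 6, 8 and~9]{HKM} for
\eqref{eq-L}, and in \cite{BBK1}, \cite{DKP}, \cite{KKP1} and~\cite{KKP2} for
\eqref{eq-N}. Let $\cD$ denote the Lipschitz functions on $\R^n$ which are
constant outside some ball. Their restrictions are dense in $C(X)$.

\begin{itemize}
\item[(P1)] Let $D\subset\Om$ be open and $g\in W(D)$ be bounded. There is a
unique solution $H_Dg$ in $D$ with $H_Dg-g\in W_0(D)$, and
$|H_Dg|\le\sup|g|$. There is also a unique solution $u=R_Dg$ of the obstacle
problem
\[
0\le u-g\in W_0(D),\qquad
\E(u,\zeta)\ge0\ \text{ if }\zeta\in W_0(D)\text{ and }u+\zeta\ge g.
\]
It is the smallest supersolution in $W(D)$ which majorizes $g$.
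\item[(P2)] Supersolutions have regularized representatives. The limit of a
uniformly bounded increasing sequence of supersolutions is a supersolution.
Solutions have continuous representatives, and uniformly bounded families of
them are locally equicontinuous. For \eqref{eq-L}, bounded locally uniform
limits of solutions are solutions.
\item[(P3)] For $g\in\cD$, the solution $Hg:=H_\Om g$ depends only on $g|_X$.
The operator $H$ preserves order, and $H(\alpha g+\beta)=\alpha Hg+\beta$ for
$\alpha,\beta\in\R$. By uniform approximation, it extends to $C(X)$, with
solutions as values. The Kellogg property holds: for q.e.\ $z\in\bdy\Om$,
\[
\lim_{\Om\ni y\to z}Hg(y)=g(z)\quad\text{for all }g\in C(X).
\]
\item[(P4)] For bounded $f$, the functions $\lP f$ and $\uP f$ are continuous in
$\Om$, and $\lP f\le\uP f$.
\end{itemize}

The letters $c$ and $C$ denote positive constants whose values may vary.

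\section{An energy estimate and sets of zero capacity}
\label{sect-energy}

The point of the following estimate is that the energies of $u$ and $v$ do not
appear in it.

\begin{lem}\label{lem-key}
Let $D\subset\Om$ be open and $u,v,\psi\in W(D)$, where $|u|,|v|\le M$ and
$\psi\ge0$. Assume that $h:=(u-v-\psi)_+\in W_0(D)$ and that
\[
\E(u,\zeta)\le0\le\E(v,\zeta)\quad\text{for all }\zeta\in W_0(D)
\text{ with }0\le\zeta\le h.
\]
Then for every $t>0$,
\[
[(h-t)_+]_D\le C[\psi]_D,
\]
where $C$ depends only on $p$, $\Lambda$ and $M/t$.
\end{lem}

\begin{proof}
After adding $M$ to $u$ and $v$ and dividing everything by $2M$, we may assume
that $0\le u,v\le1$. Then $h\le1$, so only $t<1$ is of interest. Put $\tau=t/4$,
\[
\hat u=u+\tau u^2,\qquad\hat v=v-\tau v^2,\qquad
\varphi=(\hat u-\hat v-\psi-2\tau)_+.
\]
Then $0\le\varphi\le h$, and $\varphi\ge t/2$ where $h>t$. The functions
\[
\zeta_1=(1+2\tau u)^{p-1}\varphi^p\quad\text{and}\quad
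\zeta_2=(1-2\tau v)^{p-1}\varphi^p
\]
lie between $0$ and a multiple of $h$. Hence
$\E(u,\zeta_1)\le0\le\E(v,\zeta_2)$. In the local and nonlocal case,
respectively, let
\[
Y=\int_D(|\nabla u|^p+|\nabla v|^p)\varphi^p\,d\mu,\qquad
Y=\iint(|\delta u|^p+|\delta v|^p)\bar\varphi^p\,k\,dy\,dx,
\]
where $\bar\varphi=\max\{\varphi(x),\varphi(y)\}$. Note that $Y<\infty$. We claim
that
\begin{equation}\label{eq-Y}
c\tau Y\le\E(\hat v,\varphi^p)-\E(\hat u,\varphi^p)\le CY^{1-1/p}[\psi]_D.
\end{equation}

In the local case, the homogeneity of $\A$ gives
\[
\E(u,\zeta_1)=\E(\hat u,\varphi^p)
+2\tau(p-1)\int_D(1+2\tau u)^{p-2}\varphi^p\A(x,\nabla u)\cdot\nabla u\,dx.
\]
The same identity holds for $v$, $\zeta_2$ and $\hat v$, with $-\tau$ in place
of $\tau$. Subtracting them proves the first inequality in~\eqref{eq-Y}. By
monotonicity,
\[
(\A(x,\nabla\hat v)-\A(x,\nabla\hat u))\cdot\nabla\varphi^p
\le p\varphi^{p-1}|\A(x,\nabla\hat v)-\A(x,\nabla\hat u)|\,|\nabla\psi|,
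\]
and the second one follows from H\"older's inequality.

In the nonlocal case, $\delta\hat u=m\,\delta u$, where $m=1+\tau(u(x)+u(y))$.
Therefore
\begin{align*}
J(\delta u)\,\delta\zeta_1-J(\delta\hat u)\,\delta(\varphi^p)
&=J(\delta u)\bigl((1+2\tau u(x))^{p-1}-m^{p-1}\bigr)\varphi(x)^p\\
&\quad+J(\delta u)\bigl(m^{p-1}-(1+2\tau u(y))^{p-1}\bigr)\varphi(y)^p\\
&\ge c\tau|\delta u|^p\bar\varphi^p.
\end{align*}
The corresponding expression for $v$ is at most
$-c\tau|\delta v|^p\bar\varphi^p$. This proves the first inequality. Next,
$\delta(\varphi^p)=\theta(\delta\hat u-\delta\hat v-\delta\psi)$ for some
$0\le\theta(x,y)\le p\bar\varphi^{p-1}$. Since $J$ is increasing,
\[
(J(\delta\hat v)-J(\delta\hat u))\,\delta(\varphi^p)
\le p\bar\varphi^{p-1}|J(\delta\hat v)-J(\delta\hat u)|\,|\delta\psi|.
\]
As $\bar\varphi=0$ unless $x$ or $y$ lies in $D$, H\"older's inequality
completes the proof of~\eqref{eq-Y}.

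Thus $Y\le C\tau^{-p}[\psi]_D^p$. Since $\varphi\ge t/2$ where $h>t$, we also
have $[(h-t)_+]_D^p\le Ct^{-p}Y+C[\psi]_D^p$, and the lemma follows.
\end{proof}

\begin{cor}\label{cor-comp}
Let $u$ be a subsolution and $v$ a supersolution in $\Om$, with $u\le v$ a.e.\ in
$\Om^c$ in the nonlocal case. Then $u\le v$ a.e.\ in $\Om$, provided that either
\begin{itemize}
\item[\rm(a)] $u\le v+h$ a.e.\ in $\Om$ for some $h\in W_0(\Om)$, or
\item[\rm(b)] $\limsup_{\Om\ni y\to z}(u(y)-v(y))\le0$ for q.e.\ $z\in\bdy\Om$.
\end{itemize}
\end{cor}

\begin{proof}
Let $t>0$. There are $\psi\ge0$ of arbitrarily small norm in $W(\Om)$ such that
$(u-v-t-\psi)_+$ has compact support in $\Om$. In case~(a), take $\psi=|h-h_0|$
with $h_0\in C_0^\infty(\Om)$. In case~(b), take $\psi$ equal to $\sup|u-v|$
near the exceptional set. Apply Lemma~\ref{lem-key} to $u$ and $v+t$ in a set
$D\Subset\Om$ containing that support. By~\eqref{eq-PI},
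\[
\|(u-v-2t-\psi)_+\|_{L^p(\Om,\mu)}\le C[\psi]_\Om,
\]
with $C$ independent of $\psi$. Let $\psi\to0$ and then $t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-inv}]
(a) We may assume that $0\le f_1,f_2\le1$. It is enough to show that
$\uP f_2\le v$ for every $v\in\cU_{f_1}$. Let $\psi\in W(\R^n)$ be such that
$0\le\psi\le1$ and $\psi=1$ in an open set $O$ containing the finite points at
which $f_1\ne f_2$.

Exhaust $\Om$ by open sets $D_1\subset D_2\subset\dots\Subset\Om$ and put
$u_j=R_{D_j}(v+\psi)$. By (P1), these functions increase with $j$ and are bounded
from above by $\sup v+1$. Let $u$ be the regularization of their limit. It is a
supersolution with $u\ge v+\psi$ a.e. Since $u$ and $v$ are regularized,
$u\ge v$ everywhere in $\Om$ and $u\ge v+1$ everywhere in $\Om\cap O$. Hence
$u\in\cU_{f_2}$.

If $\zeta\in W_0(D_j)$ and $0\le\zeta\le u_j-v-\psi$, then $-\zeta$ is admissible
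in the obstacle problem, so $\E(u_j,\zeta)\le0$. Thus Lemma~\ref{lem-key} applies
to $u_j$, $v$ and $\psi$. Using~\eqref{eq-PI} and letting $j\to\infty$, we get
\[
\|(\uP f_2-v-\psi-t)_+\|_{L^p(\Om,\mu)}
\le\|(u-v-\psi-t)_+\|_{L^p(\Om,\mu)}\le C[\psi]_\Om
\]
for $t>0$, with $C$ independent of $\psi$. Letting $\psi\to0$ and then $t\to0$
shows that $\uP f_2\le v$ a.e. This holds everywhere in $\Om$, because
$\uP f_2$ is continuous and $v$ is regularized.

(b) By changing signs, it suffices to consider lower semicontinuous $f$ and
$g_j\in C(X)$ increasing to $f$. By (P2) and (P3), $u=\lim_jHg_j$ is a continuous
supersolution. It belongs to $\cU_{f'}$ for some bounded $f'$ which equals $f$
q.e. Part~(a) gives $\uP f\le u$.

Applied to constant sequences, this shows that $\uP(\pm g)\le H(\pm g)$ for
$g\in C(X)$. Together with (P4), we recover the known identity $Pg=Hg$.
Consequently $u=\lim_j\lP g_j\le\lP f\le\uP f\le u$.
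\end{proof}

\section{Localization and resolutivity of Borel sets}
\label{sect-Borel}

For uniformly bounded sequences in $C(X)$, we write $f_j\preceq g_j$ if
\[
\limsup_{j\to\infty}\,(Hf_j(y)-Hg_j(y))\le0\quad\text{for all }y\in\Om.
\]
By equicontinuity, it is enough to check this on a dense subset of $\Om$. We
first show that this relation can be verified locally on $X$, however rapidly
the data oscillate.

\begin{prop}\label{prop-loc}
Let $f_j,g_j\in C(X)$ be uniformly bounded. Assume that each point of $X$ has a
neighbourhood $O$ for which there are uniformly bounded $f'_j,g'_j\in C(X)$ with
\[
f_j\le f'_j\ \text{ in }O,\qquad f'_j\preceq g'_j,\qquad g'_j\le g_j\ \text{ in }O.
\]
In the nonlocal case, assume also that
\begin{equation}\label{eq-ext}
\limsup_{j\to\infty}\int_{\Om^c}(\Theta(f_j)-\Theta(g_j))\rho\,dx\le0
\end{equation}
for all continuous nondecreasing $\Theta:\R\to\R$ and all
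$0\le\rho\in L^1(\Om^c)$. Then $f_j\preceq g_j$.
\end{prop}

\begin{proof}
Cover $X$ by finitely many such neighbourhoods $O_i$, with the sequences $f^i_j$
and $g^i_j$. Approximating $f_j,g^i_j$ from below and $f^i_j,g_j$ from above,
with errors at most $1/j$, we may assume that all these functions belong to
$\cD$. Let $M$ be a common bound for them. It suffices to consider subsequences
along which
\[
u_j:=Hf_j\to u,\quad v_j:=Hg_j\to v,\quad Hf^i_j\to u^i,\quad Hg^i_j\to v^i
\]
locally uniformly in $\Om$, and to prove that $u\le v$. We know that
$u^i\le v^i$.

Choose $0\le\psi_i\in\cD$ so that $\psi_i\ge2M$ on $X\setm O_i$ and
$\min_i\psi_i=0$ on $X$. Then $f_j-f^i_j-\psi_i\le0$ on $X$, and hence
$(Hf_j-Hf^i_j-\psi_i)_+\in W_0(\Om)$. Fix $t>0$. By Lemma~\ref{lem-key}, the
functions $(Hf_j-Hf^i_j-\psi_i-t)_+$ form a bounded sequence in $W_0(\Om)$. By
reflexivity, their limit $(u-u^i-\psi_i-t)_+$, extended by zero, belongs to
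$W_0(\Om)$. The same is true of $(v^i-v-\psi_i-t)_+$. Let $h\in W_0(\Om)$ be the
sum of all these functions and $2\min_i\psi_i$. Since
$u-v\le(u-u^i)+(v^i-v)$ for every $i$,
\begin{equation}\label{eq-uvh}
u\le v+2t+h\quad\text{in }\Om.
\end{equation}
In the local case, $u$ and $v$ are solutions. Corollary~\ref{cor-comp} then gives
$u\le v+2t$, and we let $t\to0$.

In the nonlocal case, the data on $\Om^c$ need not converge, and one more step is
required. Let $h_0\in C_0^\infty(\Om)$ and $\psi=|h-h_0|$, and let $D\Subset\Om$
be an open set containing the support of $h_0$. By~\eqref{eq-uvh} and locally
uniform convergence, there are open sets $\Om_j$ increasing to $\Om$ such that,
for large $j$, we have $D\Subset\Om_j$ and $u_j\le v_j+3t+h$ in $\Om_j$. Put
\[
d_j=u_j\chi_{\Om_j}+v_j\chi_{\Om_j^c}\in W(D)\quad\text{and}\quad
\tilde u_j=H_Dd_j.
\]
Then $(\tilde u_j-v_j-3t-\psi)_+\le|\tilde u_j-d_j|+|h_0|\in W_0(D)$.
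Lemma~\ref{lem-key} and~\eqref{eq-PI} yield
\begin{equation}\label{eq-tilde}
\|(\tilde u_j-v_j-4t-\psi)_+\|_{L^p(D)}\le C[\psi]_\Om,
\end{equation}
with $C$ independent of $j$, $D$ and $h_0$.

Now test the equations for $u_j$ and $\tilde u_j$ with
$\zeta_j=(d_j-\tilde u_j)_+\in W_0(D)$ and subtract. The contribution from
$\Om_j\times\Om_j$ is nonnegative, so
\[
\int_D\zeta_j(x)\int_{\Om_j^c}
\bigl(J(u_j(x)-u_j(y))-J(\tilde u_j(x)-v_j(y))\bigr)k(x,y)\,dy\,dx\le0.
\]
On bounded intervals, $J(a)-J(b)\ge c(a-b)^q$ for $a\ge b$, where
$q=\max\{1,p-1\}$. Also $\int_{\Om^c}k(x,y)\,dy\ge c$ for $x\in\Om$. Where
$\zeta_j(x)>0$, the inner integral is therefore at least
$c\zeta_j(x)^q+r_j(x)$, with
\[
r_j(x)=\int_{\Om_j^c}
\bigl(J(u_j(x)-u_j(y))-J(u_j(x)-v_j(y))\bigr)k(x,y)\,dy.
\]
The functions $r_j$ are uniformly bounded in $D$. Since $|\Om\setm\Om_j|\to0$ and
$u_j(x)\to u(x)$, condition~\eqref{eq-ext} with $\Theta=J(\,\cdot-u(x))$ and
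$\rho=k(x,\cdot\,)$ shows that $\liminf_jr_j(x)\ge0$ for a.e.\ $x\in D$. By
dominated convergence,
\[
\int_D\zeta_j^{1+q}\,dx\le C\int_D(r_j)_-\,dx\to0.
\]
As $u_j\le\tilde u_j+\zeta_j$ in $D$, we conclude from~\eqref{eq-tilde}, and
from~\eqref{eq-uvh} in $\Om\setm D$, that
\[
\|(u-v-4t-\psi)_+\|_{L^p(\Om)}\le C[\psi]_\Om.
\]
Letting $h_0\to h$ in $W_0(\Om)$ and then $t\to0$ gives $u\le v$.
\end{proof}

We next reformulate this in terms of finitely many functionals. Let $\cB$ be the
set of continuous functions $f:X\to[0,1]$. Let $\cC$ consist of the functionals
on $\cB$ of the form
\[
Tf=H(a+bf)(y)
\]
and, in the nonlocal case, also those of the form
\[
Tf=\int_{\Om^c}\Theta(a+bf)\rho\,dx.
\]
Here $y\in\Om$, $a,b\in C(X)$, $b\ge0$, and $\Theta$ and $\rho$ are as
in~\eqref{eq-ext}. These functionals are bounded and nondecreasing. We say that
$T$ is \emph{carried} by a closed set $S\subset X$ if $Tf$ depends only on
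$f|_S$. Fix a metric on $X$.

\begin{lem}\label{lem-split}
Let $T\in\cC$ be carried by $S$, and let $\eps,r>0$. Then there are $\gamma>0$ and
finitely many $T_i\in\cC$, carried by sets $S_i$ which meet $S$ and have diameter
less than $r$, such that for all $f,g\in\cB$,
\begin{equation}\label{eq-split}
T_if\le T_ig+\gamma\ \text{ for all }i\quad\Longrightarrow\quad Tf\le Tg+\eps.
\end{equation}
\end{lem}

\begin{proof}
At first we do not require that $S_i$ meets $S$. Partition $X$ into finitely many
Borel sets $X_l$ of diameter less than $r$. If $T$ is an integral, it suffices to
write it as the sum of the integrals over the sets $X_l\cap\Om^c$.

So let $Tf=H(a+bf)(y_0)$. Choose $\eta_l\in\cB$ equal to $1$ in a neighbourhood
of $\overline X_l$, with support of diameter less than $r$. Let $T_1,T_2,\dots$
enumerate the functionals
\[
H(\eta_l(a+bf))(y)\quad\text{and, in the nonlocal case,}\quad
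\int_{X_l\cap\Om^c}\Theta(a+bf)\rho\,dx,
\]
where $y$, $\Theta$ and $\rho$ run through countable sets that are dense,
respectively, in $\Om$, for locally uniform convergence, and in the $L^1$-norm.
If no finite subfamily will do, then there are $f_j,g_j\in\cB$ with
\[
T_if_j\le T_ig_j+1/j\ \text{ for }i\le j\quad\text{and}\quad Tf_j>Tg_j+\eps.
\]
Thus $\eta_l(a+bf_j)\preceq\eta_l(a+bg_j)$ for each $l$. In the nonlocal case,
$a+bf_j$ and $a+bg_j$ also satisfy~\eqref{eq-ext}. Proposition~\ref{prop-loc}
gives $a+bf_j\preceq a+bg_j$, which is a contradiction.

Finally, suppose that $T_if\le T_ig+\gamma$ only for those $i$ for which $S_i$
meets $S$. Take $\eta\in\cB$ equal to $1$ on $S$ and to $0$ on the remaining
$S_i$. Then $T_i(\eta f)\le T_ig+\gamma$ for all $i$, and so
$Tf=T(\eta f)\le Tg+\eps$. The remaining functionals can thus be discarded.
\end{proof}

Consider a game in which players I and II move alternately and infinitely often,
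with full knowledge of the previous moves and with finitely many options at each
move. The plays form a compact space in the product topology. Martin's
theorem~\cite{Martin75}, see also Kechris~\cite[Section~20]{Kechris}, says that
if the set of plays won by I is Borel, then the game is \emph{determined}, i.e.\
one of the players has a winning strategy.

\begin{proof}[Proof of Theorem~\ref{thm-Borel}]
The function $g_0\chi_{X\setm E}+g_1\chi_E$ can be written as $a+b\chi_{E'}$,
with $a=\min\{g_0,g_1\}$, $b=|g_1-g_0|$ and a Borel set $E'$. It is therefore
enough to consider $a+b\chi_E$, where $a,b\in C(X)$ and $b\ge0$. Fix $y\in\Om$.
In view of Theorem~\ref{thm-inv}\,(b) and (P4), all the assertions follow once
we exclude the possibility that
\begin{equation}\label{eq-gap}
\sup_{\text{compact }K\subset E}P(a+b\chi_K)(y)<\alpha<\beta<
\inf_{\text{open }G\supset E}P(a+b\chi_G)(y)
\end{equation}
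for some $\alpha$ and $\beta$. Assume \eqref{eq-gap} and put $T_0f=H(a+bf)(y)$,
$S_0=X$,
\[
\cF_0=\{f\in\cB:T_0f\ge\beta\}\quad\text{and}\quad
\cG_0=\{g\in\cB:T_0g\le\alpha\}.
\]
Then $1\in\cF_0$ and $0\in\cG_0$.

Say that nonempty sets $\cF,\cG\subset\cB$ are \emph{separated on $S$} if
$\inf_\cF T>\sup_\cG T$ for some $T\in\cC$ carried by $S$. In that case,
\begin{equation}\label{eq-sep}
\text{there are no $f\in\cF$ and $g\in\cG$ with $f\le g$ on $S$,}
\end{equation}
since otherwise $Tf=T\min\{f,g\}\le Tg$.

Given such $\cF$, $\cG$ and $T$, and $r>0$, apply Lemma~\ref{lem-split} with
$\eps<\inf_\cF T-\sup_\cG T$. For each $f\in\cF$ and $g\in\cG$ there is then an
$i$ with $T_if>T_ig+\gamma$. Partition $\cF$ and $\cG$ into finitely many nonempty
pieces, on each of which every $T_i$ oscillates by at most $\gamma/3$. Any piece
of $\cF$ and any piece of $\cG$ are separated on some closed set which meets $S$
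and has diameter less than $r$.

We iterate this construction, starting from $(\cF_0,\cG_0,S_0)$ and taking
$r=2^{-\nu}$ in step $\nu$. All the partitions and separating sets are fixed in
advance. This defines a game. In round $\nu$, player I selects a piece $\cF_\nu$
of $\cF_{\nu-1}$, and then player II selects a piece $\cG_\nu$ of $\cG_{\nu-1}$.
These pieces are separated on a set $S_\nu$, which meets $S_{\nu-1}$ and has
diameter less than $2^{-\nu}$. For every play $\pi$, the sets $S_\nu$ converge to
a point $\Pi(\pi)\in X$, and each point of $S_\nu$ is within $2^{1-\nu}$ of it.
Hence $\Pi$ is continuous. Player I wins if $\Pi(\pi)\in E$. By Martin's theorem,
the game is determined.

Suppose that I has a winning strategy. The plays that follow it form a compact
set, whose image under $\Pi$ is a compact set $K\subset E$. We claim that no
$g\in\cG_0$ equals $1$ in a neighbourhood of $K$. Indeed, let II play against the
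strategy by always selecting the piece that contains $g$. The resulting sets
$S_\nu$ converge to a point of $K$. If $g=1$ near $K$, then $g=1$ on $S_\nu$ for
large $\nu$, which contradicts~\eqref{eq-sep}. Now take $g_j\in\cB$ decreasing to
$\chi_K$, each equal to $1$ near $K$. By the claim and
Theorem~\ref{thm-inv}\,(b),
\[
P(a+b\chi_K)(y)=\lim_{j\to\infty}T_0g_j\ge\alpha,
\]
contrary to~\eqref{eq-gap}.

If II has a winning strategy, we get in the same way a compact set
$K\subset X\setm E$ such that no $f\in\cF_0$ vanishes in a neighbourhood of $K$.
Then $P(a+b\chi_{X\setm K})(y)\le\beta$, which again contradicts~\eqref{eq-gap}.
\end{proof}

\section{Oscillating data and nonresolutive functions}
\label{sect-ex}

In this section, $p\ne2$ and we are in one of the situations (a) and (b) of
Theorem~\ref{thm-counter}. Let $F=\bdy\Om$ in~(a) and
$F=\Gamma\times[0,1]^{n-1}$ in~(b). In both cases, $F\subset\bdy\Om$ is compact,
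open in $X$ and of Lebesgue measure zero. Functions on $F$ are extended by zero
to $X$.

We say that a uniformly bounded sequence $\sigma_j\in C(F)$ \emph{has mean}
$m\in\R$ if $H((\sigma_j-m)\chi_F)\to0$ in $\Om$. The first lemma says that
rapidly oscillating periodic data have a mean which depends nonlinearly on their
profile. Let $\T=\R/\mathbf Z$.

\begin{lem}\label{lem-mean}
In case {\rm(a)}, and in case {\rm(b)} for a suitable $\Gamma$, we have
$H\chi_F(x_0)>0$ for some $x_0\in\Om$. Moreover, there are continuous maps
$\vartheta_j:F\to\T$ and a translation invariant functional $\M:C(\T)\to\R$ such
that
\begin{itemize}
\item[\rm(i)] $\phi\circ\vartheta_j$ has mean $\M\phi$ for every $\phi\in C(\T)$,
\item[\rm(ii)] $\M(\alpha\phi+\beta)=\alpha\M\phi+\beta$ for $\alpha,\beta\in\R$,
and $\M\phi>0$ if\/ $0\le\phi\not\equiv0$,
\item[\rm(iii)] $\M\phi\ne\int_\T\phi\,d\theta$ for some $\phi\in C(\T)$.
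\end{itemize}
\end{lem}

\begin{proof}[Proof in case {\rm(a)}]
Here $H\chi_F=1$. Call a function on the closed upper half-plane
\emph{admissible} if it is bounded, continuous, $1$-periodic in $x$ and
$p$-harmonic for $y>0$.

If $\Phi$ and $\Psi$ are admissible and $\Phi\le\Psi$ for $y=0$, then
$\Phi\le\Psi$ everywhere. To see this, test the two equations on
$\T\times(0,\infty)$ with $\eta(y)(\Phi-\Psi-t)_+$, where $t>0$ and $\eta$
decreases linearly from $1$ to $0$ on $[R,2R]$. By the Caccioppoli inequality, the
energies of $\Phi$ and $\Psi$ on $\T\times(R,2R)$ are $O(R^{1-p})$, and hence so
is the term containing $\eta'$. Letting $R\to\infty$ and using strict
monotonicity gives $\nabla(\Phi-\Psi-t)_+=0$. Thus $\Phi\le\Psi+t$ for all $t>0$.

Put $\vartheta_j(e^{2\pi i\theta})=j\theta$. Let $\phi$ be Lipschitz and
$u_j=H(\phi\circ\vartheta_j)$. The functions $z\mapsto u_j(1+2\pi iz/j)$ are
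$p$-harmonic in discs which exhaust the upper half-plane, and their boundary
values are uniformly Lipschitz. By the interior and boundary estimates
\cite[Theorems~6.6 and~6.18]{HKM}, they are uniformly equicontinuous in the closed
discs. The functions
\[
\Phi_j(z)=u_j(e^{2\pi iz/j})
\]
are $1$-periodic and equal $\phi$ on the real axis. Since
$e^{2\pi iz/j}=1+2\pi i(z+o(1))/j$ locally uniformly, every subsequence of
$\Phi_j$ has a further subsequence which converges, locally uniformly in the
closed half-plane, to an admissible $\Phi$ with boundary values $\phi$. Such a
$\Phi$ is unique, so the whole sequence converges.

By comparison with constants, $\min_x\Phi(x,y)$ is nondecreasing in $y$ and
$\max_x\Phi(x,y)$ is nonincreasing. Their difference tends to $0$ as
$y\to\infty$, by the interior H\"older estimate. Let $\M\phi$ be their common
limit. Given $\eps>0$, we can fix $y$ so that $|u_j-\M\phi|<\eps$ on the circle of
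radius $e^{-2\pi y/j}$ for all large $j$. The maximum principle now gives~(i).

Translation invariance and~(ii) follow from the uniqueness of $\Phi$ and the
strong minimum principle. All this extends to $\phi\in C(\T)$ by uniform
approximation. Finally, Wolff~\cite{Wolff} for $p>2$ and Lewis~\cite{Lewis} for
$p<2$ proved that there is a Lipschitz admissible function $\Phi$ with
\[
\lim_{y\to\infty}\Phi(x,y)=0\ne\int_0^1\Phi(x,0)\,dx,
\]
see also~\cite{LMW}. This is~(iii).
\end{proof}

\begin{proof}[Proof in case {\rm(b)}]
Define $\M\phi$ by $\int_\T J(\phi-\M\phi)\,d\theta=0$. Translation invariance
and~(ii) are clear. For $\chi_{[0,1/3]}$, this equation has the solution
$1/(1+2^{1/(p-1)})\ne1/3$, so approximation gives~(iii).

Let $B=(-2,2)^n$ and $\Gamma_0=[0,1]$. We obtain $\Gamma_{j+1}$ from $\Gamma_j$ by
dividing each of its intervals into $2L_j$ equal closed intervals and keeping
every second one. The integers $L_j\ge2$ are chosen below. Put
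\[
\Gamma=\bigcap_j\Gamma_j,\qquad F_j=\Gamma_j\times[0,1]^{n-1},\qquad
\Om_j=B\setm F_j.
\]
Then $|F_j|=2^{-j}$. Fix $0\le\eta\in C_0^\infty(B)$ with $\eta=1$ on $F_0$.

\emph{Step 1. If $j$ is fixed and $\phi$ is Lipschitz with $\M\phi=0$, then
$u_N:=H_{\Om_j}(\eta\,\phi(Nx_1))\to0$ in $\Om_j$ as $N\to\infty$.}

Let $u$ be a locally uniform limit of a subsequence. By symmetry, it suffices to
rule out that $m:=\sup_{\Om_j}u>0$. Let $d=\dist(\,\cdot\,,\Om_j^c)$ and
\[
b_N(x)=\int_{\Om_j^c}J(u_N(x)-u_N(y))k(x,y)\,dy,\qquad x\in\Om_j.
\]
These functions are locally uniformly bounded. By the Riemann--Lebesgue lemma,
they converge a.e.\ along the subsequence to
\[
b(x)=\int_\T J(u(x)-\phi)\,d\theta\int_{F_j}k(x,y)\,dy
+J(u(x))\int_{B^c}k(x,y)\,dy.
\]
Since $\M\phi=0$ and $\Om_j$ is a Lipschitz open set, $b\ge cd^{-sp}$ where
$u\ge m/2$.

Fix $0<\beta<s$ with $(s-\beta)p<1$. Let $m/2<t<m$, $\varphi_N=(u_N-t)_+$ and
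$\xi=(d^\beta-\eps)_+$. We have the Caccioppoli type inequality
\[
J(\delta u_N)\,\delta(\varphi_N\xi^p)
\ge-C(\varphi_N(x)^p+\varphi_N(y)^p)|\delta\xi|^p.
\]
Indeed, if $u_N(x)\ge u_N(y)$, the left-hand side can be negative only when
$\varphi_N(y)>0$ and $\xi(y)>\xi(x)$. It is then at least
$|\delta u_N|^p\xi(y)^p-p|\delta u_N|^{p-1}\xi(y)^{p-1}\varphi_N(x)|\delta\xi|$,
and Young's inequality applies. Moreover,
$|\delta\xi|\le C\min\{d(x)^{\beta-1}|x-y|,|x-y|^\beta\}$, so that
\[
\int_{\R^n}|\delta\xi|^pk(x,y)\,dy\le Cd(x)^{(\beta-s)p},
\]
and the right-hand side is integrable over $\Om_j$. Testing with
$\varphi_N\xi^p$ therefore gives
\[
\int_{\Om_j}\varphi_N\xi^pb_N\,dx\le C\int_{\Om_j}\varphi_N^pd^{(\beta-s)p}\,dx.
\]
Let $N\to\infty$ and then $\eps\to0$, to obtain
\[
\int_{\Om_j}(u-t)_+d^{(\beta-s)p}\,dx
\le C(m-t)^{p-1}\int_{\Om_j}(u-t)_+d^{(\beta-s)p}\,dx,
\]
with $C$ independent of $t$. The integral is positive and finite, so this is
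impossible for $t$ close to $m$.

\emph{Step 2. If $g$ is Lipschitz with compact support in $B$, then
$H_{\Om_{j+1}}g\to H_{\Om_j}g$ in $L^1(B)$ as $L_j\to\infty$.}

Recall that $H_Dg$ is the unique minimizer of $\E(u,u)$ in $g+W_0(D)$. Thus the
energy of $H_{\Om_{j+1}}g$ is at most that of $H_{\Om_j}g$. By compactness, any
subsequence has a further subsequence converging in $L^p(B)$ to a function $u$
with the same energy bound. Since $\chi_{F_{j+1}}\to\frac12\chi_{F_j}$ weakly,
$u=g$ a.e.\ in $\Om_j^c$. As $\Om_j$ is a Lipschitz open set, this implies that
$u-g\in W_0(\Om_j)$, see Fiscella--Servadei--Valdinoci~\cite{FSV}. Hence
$u=H_{\Om_j}g$.

\emph{Step 3.} Let $\phi_0,\phi_1,\dots$ be Lipschitz functions forming a dense
subset of $\{\phi\in C(\T):\M\phi=0\}$. Given $\Gamma_j$, use Step~1 to find
$N_j$ such that the functions $g_{i,j}=\eta\,\phi_i(N_jx_1)$ satisfy
\[
\int_{\Om_j}|H_{\Om_j}g_{i,j}|\,dx\le2^{-j}\quad\text{for }i\le j.
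\]
Then use Step~2 to choose $L_j$ so that
$\|H_{\Om_{j+1}}g-H_{\Om_j}g\|_{L^1(B)}\le2^{-j-2}$ for $g=\eta$ and for all
$g=g_{i,l}$ with $i\le l\le j$.

The union of the spaces $W_0(\Om_j)$ is dense in $W_0(\Om)$. For each of these
$g$, the functions $H_{\Om_j}g$ thus form a minimizing sequence for the problem in
$\Om$, and converge to $Hg$. It follows that
\[
\int_\Om H\eta\,dx\ge|F_0|-\tfrac12>0\quad\text{and}\quad
\int_\Om|Hg_{i,j}|\,dx\le2^{-j}(2+\sup|\phi_i|)\quad\text{for }i\le j.
\]
Note that $\eta=\chi_F$ on $X$. By equicontinuity and density, (i) holds with
$\vartheta_j(x)=N_jx_1$.
\end{proof}

From now on, the two cases are treated together, and all topological notions
refer to $F$. For $g\in C(F)$, let $Qg=Hg(x_0)/H\chi_F(x_0)$. For bounded
$f:F\to\R$, put
\[
Q^+f=\inf\{Qg:f\le g\in C(F)\},\qquad Q^-f=\sup\{Qg:f\ge g\in C(F)\}.
\]
These functionals preserve order and constants, and are Lipschitz in the supremum
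norm.

If $v\in\cU_f$, then $\ell(z)=\liminf_{\Om\ni y\to z}v(y)$ is a lower
semicontinuous majorant of $f$ on $F$. Since $|F|=0$, we have $v\in\cU_g$, and so
$v\ge Hg$, for every continuous $g\le\ell$. This and the dual argument give
\begin{equation}\label{eq-PQ}
\frac{\uP f(x_0)}{H\chi_F(x_0)}\ge\inf_{\ell\ge f}Q^-\ell
\quad\text{and}\quad
\frac{\lP f(x_0)}{H\chi_F(x_0)}\le\sup_{h\le f}Q^+h,
\end{equation}
where $\ell$ and $h$ are bounded and, respectively, lower and upper
semicontinuous.

We write $\langle a,b\rangle_A$ for the function which equals $b$ on $A$ and $a$
on $F\setm A$.

\begin{lem}\label{lem-subst}
Let $\sigma_j\in C(F)$ have mean $m$, and let $A_j\subset F$.
\begin{itemize}
\item[\rm(a)] If $a,b\in C(F)$, then $H(a+b\sigma_j)\to H(a+bm)$ in $\Om$.
\item[\rm(b)] If $\chi_{A_j}\le\sigma_j\le1$, and $a\le b$ are bounded and upper
semicontinuous, then
$\limsup_jQ^+\langle a,b\rangle_{A_j}\le Q^+((1-m)a+mb)$.
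\item[\rm(c)] If\/ $0\le\sigma_j\le\chi_{A_j}$, and $a\le b$ are bounded and lower
semicontinuous, then
$\liminf_jQ^-\langle a,b\rangle_{A_j}\ge Q^-((1-m)a+mb)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We may assume that $m=0$. Let $\eps>0$. Each $z\in X$ has a neighbourhood in
which
\[
a+b\sigma_j\le a(z)+\eps+b(z)\sigma_j\ \text{ for all }j
\quad\text{and}\quad a(z)+\eps\le a+2\eps.
\]
Moreover, $a(z)+\eps+b(z)\sigma_j\preceq a(z)+\eps$ by (P3). In the nonlocal
case, \eqref{eq-ext} holds for $a+b\sigma_j$ and $a+2\eps$, because $|F|=0$.
Proposition~\ref{prop-loc} gives $a+b\sigma_j\preceq a+2\eps$. Let $\eps\to0$, and
then change the signs of $a$ and $b$.

(b) If $a'\ge a$ and $b'\ge b$ are continuous, then
$\langle a,b\rangle_{A_j}\le(1-\sigma_j)a'+\sigma_jb'$. By~(a), the upper limit is
at most $Q((1-m)a'+mb')$. Let $a'$ and $b'$ decrease to $a$ and $b$. By
compactness, $(1-m)a'+mb'$ eventually lies below any given continuous function
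that strictly exceeds $(1-m)a+mb$. This proves~(b), and (c) is similar.
\end{proof}

Call a sequence of sets $N_l\subset F$ \emph{negligible} if
$\chi_{N_l}\le\sigma_l\le1$ for some $\sigma_l\in C(F)$ with mean $0$. Then
$1-\sigma_l$ has mean $1$, so Lemma~\ref{lem-subst}\,(b) applies to $N_l$ with
$m=0$, and (c) applies to $F\setm N_l$ with $m=1$.

\begin{lem}\label{lem-three}
There are $g^1_l,g^2_l,g^3_l\in C(F)$ with $g^1_l+g^2_l+g^3_l=1$, such that each of
the three sequences $N^i_l=\{|g^i_l|\ge\frac14\}$ is negligible.
\end{lem}

\begin{proof}
The functional $\M$ is not additive. Otherwise it would be given by a translation
invariant probability measure, contrary to Lemma~\ref{lem-mean}\,(iii). Take
$\phi_1$ and $\phi_2$ with $\M(\phi_1+\phi_2)\ne\M\phi_1+\M\phi_2$. The functions
\[
\phi_1-\M\phi_1,\qquad\phi_2-\M\phi_2,\qquad\M(\phi_1+\phi_2)-\phi_1-\phi_2
\]
are annihilated by $\M$, and their sum is a nonzero constant. Dividing by this
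constant and composing with $\vartheta_j$, we get three sequences $e^i_j$ with
mean $0$ and sum $1$. Let $M$ be a bound for them.

For $g\in C(F)$ and fixed $l$, we have
$(g+e^i_j/l)^2\le g^2+2ge^i_j/l+M^2/l^2$. By Lemma~\ref{lem-subst}\,(a),
\[
\int_\Om H\bigl((g+e^i_j/l)^2\bigr)\,dx\le\int_\Om H(g^2)\,dx+\frac{(M^2+1)|\Om|}{l^2}
\]
for large $j$. We can thus choose $j_1,\dots,j_l$ successively so that
$g^i_l=(e^i_{j_1}+\dots+e^i_{j_l})/l$ satisfies
\[
\int_\Om H\bigl((g^i_l)^2\bigr)\,dx\le\frac{(M^2+1)|\Om|}{l},\qquad i=1,2,3.
\]
By equicontinuity, $\sigma_l=\min\{1,16(g^i_l)^2\}$ has mean $0$.
\end{proof}

For the open sets $U_l=\{|g^1_l|<\frac13\}$ and $V_l=\{|g^2_l|<\frac13\}$, it
follows that
\begin{equation}\label{eq-UV}
F\setm U_l,\quad F\setm V_l\quad\text{and}\quad\overline U_l\cap\overline V_l
\quad\text{are all negligible.}
\end{equation}
This is impossible for a linear equation.

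The next proof imitates a player who may at each stage either wait or stake
everything on a bet worth at most $\frac12$, and who receives $\frac12$ for
waiting forever. A lower semicontinuous majorant of this payoff insures late bets
against loss, and so has a strictly larger value.

\begin{proof}[Proof of Theorem~\ref{thm-counter}]
Choose continuous $\phi^\pm:\T\to[0,1]$ so that $\phi^+=1$ on $[0,\frac14]$,
$\phi^+(\theta+\frac12)=1-\phi^+(\theta)$, and $\phi^-\not\equiv0$ vanishes
outside $(0,\frac14)$. By Lemma~\ref{lem-mean}, $\M\phi^+=\frac12$ and
$0<m:=\M\phi^-<1$. The open sets $\Sigma_j=\vartheta_j^{-1}((0,\frac14))$ satisfy
\begin{equation}\label{eq-Sigma}
\phi^-\circ\vartheta_j\le\chi_{\Sigma_j}\le\chi_{\overline\Sigma_j}
\le\phi^+\circ\vartheta_j.
\end{equation}
Put $\lambda=(1+m)/2$ and fix $\frac12<\alpha<\beta<\lambda$.

We construct open sets $G_\nu$ and compact sets $K_\nu$, with
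$G_\nu\subset G_{\nu+1}\subset K_{\nu+1}\subset K_\nu$, such that the functions
\[
b_\nu=\tfrac12(\chi_{\overline G_\nu}+\chi_{K_\nu}),\quad
c_\nu=(1-\lambda)\chi_{G_\nu}+\lambda\chi_{K_\nu^\circ},\quad
d_\nu=\tfrac12(\chi_{G_{\nu+1}}+\chi_{K_\nu^\circ})
\]
satisfy
\begin{equation}\label{eq-ind}
Q^+b_\nu<\alpha,\qquad Q^-c_\nu>\beta\qquad\text{and}\qquad Q^-d_\nu>\beta.
\end{equation}
The first two inequalities hold for $G_0=\varnothing$ and $K_0=F$. Assume that they
hold for $G_\nu$ and $K_\nu$, and let
\[
G_{\nu+1}=G_\nu\cup(K_\nu^\circ\cap U_l\cap\Sigma_j),\qquad
K_{\nu+1}=\overline G_{\nu+1}\cup(K_\nu\cap\overline V_l).
\]
We check the required inequalities when first $l$ and then $j$ is chosen large.
Each check uses Lemma~\ref{lem-subst} with \eqref{eq-UV} or~\eqref{eq-Sigma}.

First, $c_{\nu+1}\ge\langle\chi_{G_\nu},c_\nu\rangle_{V_l}$. Hence
$Q^-c_{\nu+1}>\beta$ for large $l$ and all $j$.

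Second, $d_\nu=\langle a,a_l\rangle_{\Sigma_j}$, where
\[
a=\tfrac12(\chi_{G_\nu}+\chi_{K_\nu^\circ})\quad\text{and}\quad
a_l=\max\{a,\chi_{K_\nu^\circ\cap U_l}\}
\]
are lower semicontinuous. We have $a\le c_\nu$ and
$(1-m)a+ma_l=\langle a,c_\nu\rangle_{U_l}$. For large $l$, the value of $Q^-$ on
this function exceeds $\beta$. For such $l$ and large $j$, we get
$Q^-d_\nu>\beta$.

Third, $b_{\nu+1}\le\langle a',b'\rangle_{\overline\Sigma_j}$, where
\[
a'=\max\{\chi_{\overline G_\nu},\tfrac12\chi_{K_\nu\cap\overline V_l}\}
\quad\text{and}\quad b'=\max\{a',\chi_{K_\nu\cap\overline U_l}\}
\]
are upper semicontinuous. Here
$\frac12(a'+b')\le\langle b_\nu,1\rangle_{\overline U_l\cap\overline V_l}$. For
large $l$, the value of $Q^+$ on this function is less than $\alpha$. For such $l$
and large $j$, we get $Q^+b_{\nu+1}<\alpha$. This completes the induction.

Let $G=\bigcup_\nu G_\nu$, $K=\bigcap_\nu K_\nu$ and $f=\frac12(\chi_G+\chi_K)$.
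Then $G\subset K$. Let $\eps>0$. If $h\le f$ is upper semicontinuous, then the
compact set $\{h\ge\frac12+\eps\}$ is contained in $G$, and hence in some
$G_\nu$. Thus $h\le b_\nu+\eps$. If $\ell\ge f$ is lower semicontinuous, then the
compact set $\{\ell\le\frac12-\eps\}$ is disjoint from $K$, and hence from some
$K_\nu$. Thus $\ell\ge d_\nu-\eps$. Letting $\eps\to0$, we see from~\eqref{eq-ind}
that $Q^+h\le\alpha$ and $Q^-\ell\ge\beta$. By~\eqref{eq-PQ},
\[
\lP f(x_0)\le\alpha H\chi_F(x_0)<\beta H\chi_F(x_0)\le\uP f(x_0).\qedhere
\]
\end{proof}

We end the paper by encoding arbitrary games into boundary data. For
$A\subset\{0,1\}^{\mathbf N}$, the game $A$ is the one in which I and II choose
binary digits alternately and I wins if the resulting sequence lies in $A$.
Finite games $A'\subset\{0,1\}^\nu$ are defined similarly. Analytic determinacy
means that the game $A$ is determined for every analytic $A$. Moves with finitely
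many options can be coded by blocks of digits, so this also covers the games in
Section~\ref{sect-Borel}.

\begin{proof}[Proof of Theorem~\ref{thm-analytic}]
If $E$ is analytic, then so is $\Pi^{-1}(E)$ in the proof of
Theorem~\ref{thm-Borel}. Under analytic determinacy, that proof applies without
change.

For the converse, we construct for each $\nu\ge0$ a partition of $F$ into Borel
sets $W_\nu^{\rm I}$ and $W_\nu^{\rm II}$ and compact, possibly empty, sets
$Z_\tau$, $\tau\in\{0,1\}^\nu$. For $A'\subset\{0,1\}^\nu$, put
\[
E_\nu(A')=W_\nu^{\rm I}\cup\bigcup_{\tau\in A'}Z_\tau.
\]
We require that
\begin{equation}\label{eq-sim}
Q^-\chi_{E_\nu(A')}>\tfrac23\ \text{ if I wins }A',\qquad
Q^+\chi_{E_\nu(A')}<\tfrac13\ \text{ if II wins }A'.
\end{equation}
This holds for $\nu=0$ with $Z_\varnothing=F$. To pass from $\nu$ to $\nu+1$,
consider the pairwise disjoint sets
\[
Y_0=\{|g^1_l|\le\tfrac14\}\setm V_l,\qquad
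Y_1=\{|g^2_l|\le\tfrac14\}\setm U_l\qquad\text{and}\qquad U_l\cap V_l,
\]
where $l$ is large. Let $Z_{\tau i}=Z_\tau\cap Y_i$, $i=0,1$, which are compact.
Add $Z_\tau\cap U_l\cap V_l$ to the set $W_\nu$ of the player who makes move
$\nu+1$, and add the rest of $Z_\tau$ to that of the opponent.

Suppose that I makes this move. For $A'\subset\{0,1\}^{\nu+1}$, let $A''$ consist
of those $\tau$ for which $\tau i(\tau)\in A'$ for some digit $i(\tau)$. The games
$A'$ and $A''$ have the same winner, and
\[
E_{\nu+1}(A')\setm E_\nu(A'')\subset U_l\cap V_l,\qquad
E_\nu(A'')\setm E_{\nu+1}(A')\subset\bigcup_{\tau\in A''}
\bigl(Z_\tau\cap N_l^{i(\tau)+1}\bigr).
\]
Both right-hand sides are negligible as sequences in $l$. For the second one,
take cut-off functions $\eta_\tau$ with disjoint supports and equal to $1$ on
$Z_\tau$. Let $\sigma^\tau_l$ be the functions showing that $N_l^{i(\tau)+1}$ is
negligible. Near each point of $X$, the sum $\sum_\tau\eta_\tau\sigma^\tau_l$ is
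majorized by a single $\sigma^\tau_l$, so it has mean $0$ by
Proposition~\ref{prop-loc}. If II makes the move, the same argument applies to the
complementary sets, and again both differences are negligible.

For any set $E\subset F$, we have $Q^+\chi_E=Q^+\chi_{\overline E}$ and
$Q^-\chi_E=Q^-\chi_{E^\circ}$. Lemma~\ref{lem-subst} therefore shows that the
finitely many inequalities~\eqref{eq-sim} hold at level $\nu+1$ when $l$ is large.

The points which at every level lie in some $Z_\tau$ form a compact set $Z$.
Recording these $\tau$ defines a continuous map $\Pi:Z\to\{0,1\}^{\mathbf N}$. Let
$A\subset\{0,1\}^{\mathbf N}$ be analytic. Then
\[
E=\Pi^{-1}(A)\cup\bigcup_\nu W_\nu^{\rm I}
\]
is analytic. If $\chi_E$ is resolutive, then $P\chi_E(x_0)/H\chi_F(x_0)$ is either
greater than $\frac13$ or less than $\frac23$.

In the first case, \eqref{eq-PQ} provides an upper semicontinuous $h\le\chi_E$ with
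$Q^+h>\frac13$. For small $\eps>0$, the compact set $K=\{h\ge\eps\}\subset E$ then
has $Q^+\chi_K>\frac13$. Let
\[
A_\nu=\{\tau\in\{0,1\}^\nu:Z_\tau\cap K\ne\varnothing\}.
\]
Since $K\subset E_\nu(A_\nu)$, player I wins each finite game $A_\nu$,
by~\eqref{eq-sim}. The strategies which win $A_\nu$ form a decreasing sequence of
nonempty closed subsets of the compact space of strategies. Hence one strategy
wins all these games. For any play that follows it, the corresponding compact sets
$Z_\tau\cap K$ are nonempty and nested. They have a common point in $Z\cap E$, so
the play belongs to $A$. Thus I wins $A$.

In the second case, we similarly find a compact set $K\subset F\setm E$ with
$Q^-\chi_{F\setm K}<\frac23$. With $A_\nu$ defined as above,
$E_\nu(\{0,1\}^\nu\setm A_\nu)\subset F\setm K$. By~\eqref{eq-sim}, player II can
force the position into $A_\nu$ for each $\nu$, and the same argument shows that II
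wins $A$. The game $A$ is therefore determined.
\end{proof}

\end{document}
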